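\documentclass[prl,aps,showpacs,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ex}{\mathbb{E}}
\begin{document}
\title{Optimal noise resistance of two-setting Bell inequalities for maximally entangled high-dimensional systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much white noise a maximally entangled state of two $d$-dimensional systems can tolerate in a Bell test with two measurements per party. The critical visibility is $1/2+\Theta(d^{-1/3})$. It is reached, up to the constant in the second term, by an inequality of the Clauser-Horne-Shimony-Holt form with new correlation functions, and we prove that no inequality and no measurements give a better order. Complete von Neumann measurements reach $1/2+O(d^{-1/5})$. The inequality of Collins \emph{et al.} [Phys. Rev. Lett. {\bf 88}, 040404 (2002)], whose critical visibility tends to $0.6734$, is therefore not the most resistant to noise, contrary to a long-standing conjecture. We also give a counterexample with eleven pairs of qubits, and the limiting critical visibility for any number of settings.
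\end{abstract}

\pacs{03.65.Ud, 03.67.-a} \maketitle

Entangled particles can be correlated in ways that no local hidden variable theory allows \cite{epr,bell}. In practice the correlations are diluted by noise, so a natural figure of merit for a Bell test is the amount of noise that it survives. For two maximally entangled spin-$1/2$ particles, the Clauser-Horne-Shimony-Holt (CHSH) inequality \cite{chsh} is violated whenever the visibility exceeds $1/\sqrt2$. Numerical work \cite{mzk,dkz} showed that particles of higher dimension $d$ do better, still with two measurements per party.

Collins, Gisin, Linden, Massar and Popescu (CGLMP) \cite{cglmp} explained these numbers by a family of inequalities, and Fu \cite{fu} brought the family into the CHSH form by generalizing the correlation functions. With Fourier measurements on the maximally entangled state, its critical visibility decreases with $d$ towards $0.6734$. Ref.~\cite{cglmp} suggested on numerical grounds, and Ref.~\cite{fu} concluded, that this resistance to noise is maximal. The corresponding claim for the Fourier measurements is part of Problem 27B of Ref.~\cite{oqp}. To our knowledge, no lower two-setting threshold has been reported for this state. The CGLMP expression does approach its algebraic maximum, but on other states \cite{acin,zg,zrgw}. Man\v{c}inska and Vidick \cite{mv} found two-setting games that are won with an error polynomially small in $d$; their concern was the entanglement required. In the opposite direction, symmetric extensions give a local model up to visibility $1/2+1/(2d+2)$ \cite{tds,werner}.

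In this letter, we close the gap between $1/2$ and $0.6734$. We define correlation functions over a finite field, and show that the resulting CHSH-type inequality has a critical visibility that tends to $1/2$. Then we prove that its rate of convergence is optimal among all two-setting Bell inequalities. Finally, we compare it with the Fourier measurements and treat an arbitrary number of settings.

The scenario is the usual one. Alice measures $A_1$ or $A_2$, Bob measures $B_1$ or $B_2$, and they share the state
\begin{equation}
\rho_v=v|\Phi\rangle\langle\Phi|+(1-v)\frac{\openone}{d^2},\quad
|\Phi\rangle=\frac1{\sqrt d}\sum_{l=1}^{d}|l\rangle|l\rangle .
\end{equation}
Let $v_d$ be the largest visibility $v$ at which the joint probabilities have a local model for every choice of the four measurements. These may be arbitrary positive-operator-valued measures (POVMs) with any finite number of outcomes. Let $v_d^{\rm N}$ be the same quantity for complete von Neumann measurements, i.e., orthonormal bases, as used in Refs.~\cite{cglmp,fu}. Our main result is that, for every $d\ge2$,
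\begin{align}
\tfrac12+2\times10^{-5}\,d^{-1/3}\le v_d&\le\tfrac12+12\,d^{-1/3},\label{main}\\
v_d\le v_d^{\rm N}&\le\tfrac12+20\,d^{-1/5}.\label{mainN}
\end{align}
The constants have not been optimized.

We begin with the correlation functions. Let $F$ be the field with $q$ elements, where $q$ is a power of $2$, and let $\Tr:F\to\{0,1\}$ be its trace. The trace is additive and satisfies $\Tr z^2=\Tr z$. Every element of $F$ has a unique square root, and the square root is additive as well. An outcome of $A_i$ or $B_j$ is either a ``blank'' or a quadruple
\begin{equation}
\begin{aligned}
A_i&=(t,u,x,y), &&\Tr u=\Tr x=i-1,\\
B_j&=(t',u',x',y'), &&u'=j-1 .
\end{aligned}\label{out}
\end{equation}
Here $t,t'\in\{1,\dots,m\}$ are labels and the other entries lie in $F$. For two quadruples we put
\begin{equation}
\Delta=y+y'+ux'+u'x+\sqrt{xx'} .
\end{equation}
We give a pair of outcomes the weight $f=0$ if one of them is blank or $t\ne t'$. Otherwise $f=+1$ if $\Delta=0$, and $f=-1$ if $\Delta\neq0$. Weights $\pm1$ and $0$ are used in a similar way in the expression $I_3$ of Ref.~\cite{cglmp}. The correlation functions are
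\begin{equation}
Q_{ij}=\pm\sum_{A,B}f(A,B)\,P(A_i=A,B_j=B),\label{Q}
\end{equation}
with the minus sign for $Q_{21}$ only. They lie in $[-1,1]$, and we claim that every local theory obeys
\begin{equation}
I=Q_{11}+Q_{12}-Q_{21}+Q_{22}\le2 .\label{I}
\end{equation}

By convexity it suffices to consider fixed outcomes for all four measurements. Then $I$ is the sum of the weights of the four pairs, which form a cycle $A_1B_1A_2B_2$.

Case 1. Some outcome is blank. The two pairs containing it have weight $0$, so $I\le2$.

Case 2. No outcome is blank and the labels are not all equal. Going around the cycle, the label changes at least twice. Again two weights vanish.

Case 3. All four labels are equal. Put $\alpha=u_1+u_2$, $\xi=x_1+x_2$ and $\xi'=x_1'+x_2'$, where the index is the setting. By (\ref{out}), $\Tr\alpha=\Tr\xi=1$, so $\xi\ne0$. The four values of $\Delta$ add up to $\alpha\xi'+\xi+\sqrt{\xi\xi'}$. Suppose that this vanishes. Squaring and multiplying by $\alpha^2/\xi^2$ gives
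\begin{equation}
z^2+z=\alpha^2,\qquad z=\alpha^2\xi'/\xi .
\end{equation}
The left side has trace $0$ and the right side has trace $1$, which is impossible. So some weight is $-1$, and $I\le3-1=2$. This proves (\ref{I}).

We turn to the quantum value, and first construct measurements for a single label. Write $\chi(z)=(-1)^{\Tr z}$ and $H|l\rangle=q^{-1/2}\sum_{z\in F}\chi(lz)|z\rangle$. In $\mathbb C^q\otimes\mathbb C^q$, consider the real vectors
\begin{equation}
\begin{aligned}
|\phi_{uxy}\rangle&=\sum_s\chi(sy)\,|s\rangle\otimes|u+sx\rangle,\\
|\phi'_{u'x'y'}\rangle&=\sum_s\chi(sy')\,|s\rangle\otimes H|u'+sx'\rangle .
\end{aligned}\label{vec}
\end{equation}
Since $\chi(s^2xx')=\chi(s\sqrt{xx'})$, the term $s$ contributes
\begin{equation}
q^{-1/2}\chi(uu')\chi(s\Delta)\label{term}
\end{equation}
to their inner product. We use these vectors in two ways. In each, $d_0$ denotes the dimension of the space, and $\varepsilon$ is a bound on the probability of $\Delta\ne0$ in the maximally entangled state, valid for all four pairs of settings.

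(i) POVMs. Let $s$ run over $F\setminus\{0,1\}$, so that $d_0=q(q-2)$. For such $s$, the hyperplane $\{\Tr z=0\}$ differs from its multiple by $s$. Hence $u+sx$ takes each value $q/4$ times as $(u,x)$ runs over the pairs allowed by (\ref{out}). Also, $u'+sx'$ takes each value once. Summing over $y$ or $y'$ removes the cross terms between different $s$. It follows that the operators $4q^{-2}|\phi\rangle\langle\phi|$ form a POVM for each setting of Alice, and the operators $q^{-1}|\phi'\rangle\langle\phi'|$ form one for each setting of Bob. There are $q^4/4$ pairs of outcomes with $\Delta=0$. By (\ref{term}), each has probability $4q^{-3}(q-2)^2/(qd_0)$. The total is $1-2/q$, so $\varepsilon=2/q$.

(ii) Orthonormal bases. Let $q=k^2$, and let $K\subset F$ be the subfield with $k$ elements, on which the trace vanishes. Fix $\omega$ with $\Tr\omega=1$, so that $\omega\notin K$. For $A_i$, restrict $u$ and $x$ to $(i-1)\omega+K$, in agreement with (\ref{out}). Let $s$ run over all of $F$, but for $s\in K$ replace $sx$ and $sx'$ in (\ref{vec}) by $\omega x$ and $\omega x'$. For every $s$, the value in the second register now determines $(u,x)$, or $x'$. So the vectors $q^{-1/2}|\phi\rangle$ and $q^{-1/2}|\phi'\rangle$ form an orthonormal basis for each setting, with $d_0=q^2=k^4$. Only $k$ of the terms (\ref{term}) have changed, and at most in sign. Each of the $q^3$ pairs with $\Delta=0$ thus has probability at least $(q-2k)^2/q^5$. The total is at least $(1-2/k)^2$, so we may take $\varepsilon=4/k$.

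Now split $\mathbb C^d$ into $m=\lfloor d/d_0\rfloor$ blocks of dimension $d_0$ and a remainder. Each party reports the number of the block as the label, and performs the above measurement inside the block. Outcomes in the remainder, measured in any basis, count as blanks. In the state $|\Phi\rangle$, the parties find the same block with probability $md_0/d\ge1-1/m$, and it is maximally entangled. In white noise they find the same block with probability at most $1/m$. Therefore
\begin{equation}
I(\rho_v)\ge4\,[\,v(1-2\varepsilon)-1/m\,],
\end{equation}
and for $\varepsilon<1/2$ the inequality (\ref{I}) is violated whenever
\begin{equation}
v>\frac{1/2+1/m}{1-2\varepsilon}.\label{thr}
\end{equation}
In (i), choose $d^{1/3}/2<q\le d^{1/3}$. Then $m\ge q$, and for $q\ge8$ the right side of (\ref{thr}) is at most $1/2+3/(q-4)\le1/2+12d^{-1/3}$. In (ii), choose $d^{1/5}/2<k\le d^{1/5}$. Then $m\ge k$, and for $k\ge16$ it is at most $1/2+5/(k-8)\le1/2+20d^{-1/5}$. For smaller $d$ these bounds exceed $1$. This proves the upper bounds in (\ref{main}) and (\ref{mainN}). It also shows that $I$ tends to its algebraic maximum $4$ on the maximally entangled state, where the CGLMP value found in Refs.~\cite{cglmp,fu} stays below $2.97$.

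We next prove that no two-setting test achieves a better order. Take any four POVMs. Merging outcomes preserves locality, so we may assume that all elements have rank one. Denote the outcomes of $A_1,B_1,A_2,B_2$ by $a,b,c,e$. Write Alice's elements as $|a\rangle\langle a|$ and $|c\rangle\langle c|$, and the transposes of Bob's as $|b\rangle\langle b|$ and $|e\rangle\langle e|$. Number the pairs $(a,b)$, $(b,c)$, $(c,e)$, $(e,a)$ by $i=1,\dots,4$. In the state $|\Phi\rangle$, the joint and marginal probabilities are
\begin{equation}
P_1(a,b)=|\langle a|b\rangle|^2/d,\qquad\mu(a)=\langle a|a\rangle/d,
\end{equation}
and similarly for the other pairs. In white noise the outcomes are independent, with the same marginals. For a function $h_i$ of the pair $i$, let $\langle h_i\rangle$ be its mean under $P_i$ and $\langle h_i\rangle_0$ its mean under the product of the marginals.

For $i\ne j$ there is a distribution $M_{ij}$ of $(a,b,c,e)$ in which the pairs $i$ and $j$ follow $P_i$ and $P_j$, while the other two pairs follow white noise. For opposite pairs, take the product of $P_i$ and $P_j$. For adjacent pairs, take the Markov chain through their common outcome, and draw the fourth outcome independently. In particular, $(M_{13}+M_{24})/2$ is a local model for $v=1/2$.

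Now set $v=1/2+2\times10^{-5}d^{-1/3}$, so that
\begin{equation}
\kappa\equiv\frac{2v-1}{1-v}<10^{-4}d^{-1/3},\label{kappa}
\end{equation}
and suppose that some Bell inequality is violated. We reach a contradiction in five steps. The first three show that the chains $a,b,c$ favored by the inequality connect only a sparse set of pairs $(a,c)$, after a suitable division into clusters. The last two show that dimension $d$ is too small for this.

Step 1. We put the inequality into a normal form. It can be written as
\[
Z=h_1(a,b)+h_2(b,c)+h_3(c,e)+h_4(e,a)\ge0
\]
for all $a,b,c,e$. Let $S=\sum_i\langle h_i\rangle$ and $N=\sum_i\langle h_i\rangle_0\ge0$. Violation means $vS+(1-v)N<0$. We may therefore rescale so that $S=-1$, and then $N<1+\kappa$.

Let $g_i\ge0$ be the mean of $Z$ when the pair $i$ is held fixed and the opposite pair is drawn from its distribution $P_{i\pm2}$. Adding these four functions gives
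\begin{equation}
\sum_ig_i=Z+w(a)+w(b)+w(c)+w(e)+S .\label{sumg}
\end{equation}
Here $w(a)=\sum_b\mu(b)h_1(a,b)+\sum_e\mu(e)h_4(e,a)$, and the other $w$ are defined cyclically. Averaging $Z$ over $M_{23}$ at fixed $a$ shows that $w(a)+\langle h_2\rangle+\langle h_3\rangle\ge0$. Together with the three analogous inequalities, this shows that the sum of the four $w$ is at least $-2S=2$. The mean of this sum is $2N$. Hence (\ref{sumg}) gives
\begin{gather}
G\equiv\sum_ig_i-1\ge0,\label{G}\\
\sum_i\langle g_i\rangle=2N-2<2\kappa,\quad
\sum_i\langle g_i\rangle_0=3N-1<2+3\kappa .\nonumber
\end{gather}
If $\{i,j,i',j'\}=\{1,2,3,4\}$, the means of $G$ under $M_{ij}$ and $M_{i'j'}$ add up to $\sum_i(\langle g_i\rangle+\langle g_i\rangle_0)-2<5\kappa$. Both are nonnegative, so
\begin{equation}
\Ex_{M_{ij}}[\,G+g_i+g_j\,]\le7\kappa\qquad(i\neq j).\label{slack}
\end{equation}

Step 2. We construct quantities that are nearly equal on correlated outcomes. Define $X(a,c)=\min_b[g_1(a,b)+g_2(b,c)]$. For all $b$ and $e$, it lies between $1-g_3-g_4$ and $g_1+g_2$, and these differ by $G$. Thus
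\begin{equation}
|X-g_2|\le G+g_1,\qquad|X-(1-g_3)|\le G+g_4 .\label{X}
\end{equation}
Draw an independent reference pair $(c^*,e^*)$ from $P_3$, and put
\begin{align*}
L(a)&=X(a,c^*),&L(b)&=g_2(b,c^*),\\
L(c)&=g_3(c,e^*),&L(e)&=1-g_3(c^*,e).
\end{align*}
Let $D_i$ be the mean absolute difference between the two values of $L$ on the pair $i$, averaged over $P_i$ and over the reference pair.

By (\ref{X}) and (\ref{slack}), the distribution $M_{13}$ gives $D_1\le7\kappa$, and $M_{24}$ gives $D_4\le7\kappa$. To bound $D_2$, draw $a^*$ from $P_4$ conditioned on $e^*$. Then $(a^*,b,c^*,e^*)$ follows $M_{34}$, and $(a^*,b,c,e^*)$ follows $M_{24}$. By (\ref{slack}), both $g_2(b,c^*)$ and $g_3(c,e^*)$ differ from $1-g_1(a^*,b)$ by at most $7\kappa$ on average. So $D_2\le14\kappa$.

For quantum correlations, any real functions of the four outcomes satisfy $D_3\le3(D_1+D_2+D_4)$. To see this, first let them take only the values $0$ and $1$. Dilate the POVMs to projective measurements on a state $|\Psi\rangle$. Two functions measured on opposite sides then disagree with probability $\|(\Pi-\Pi')|\Psi\rangle\|^2$, where $\Pi$ and $\Pi'$ project on the value $1$. The claim follows from the triangle and Cauchy-Schwarz inequalities. It extends to real functions by integrating over their level sets. Applying it for each reference pair, we obtain
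\begin{equation}
D_3=\Ex\,|g_3(c,e^*)+g_3(c^*,e)-1|\le84\kappa .\label{D3}
\end{equation}

Let $Y_0(c,c^*)$ be the mean of $g_3(c,e^*)$ over $e^*$ conditioned on $c^*$. Define $Y(c,c^*)=[1+Y_0(c,c^*)-Y_0(c^*,c)]/2$, so that
\begin{equation}
Y(c,c^*)+Y(c^*,c)=1 .\label{anti}
\end{equation}
By Jensen's inequality, (\ref{D3}) implies $\Ex|Y-Y_0|\le42\kappa$, and the bound on $D_2$ implies $\Ex|g_2(b,c^*)-Y_0(c,c^*)|\le14\kappa$. We have arrived at
\begin{equation}
\begin{aligned}
\Ex\,|X(a,c^*)-g_2(b,c^*)|&\le7\kappa,\\
\Ex\,|g_2(b,c^*)-Y(c,c^*)|&\le56\kappa,
\end{aligned}\label{close}
\end{equation}
where $(a,b)$ follows $P_1$, $(b,c)$ follows $P_2$, and $c^*$ is independent with distribution $\mu$.

Step 3. We divide the outcomes into random clusters. Draw $\theta$ uniformly from $(1/4,1/2)$, and draw outcomes $c_1,\dots,c_n$ of $A_2$ independently from $\mu$. The signature of $a$ is the set of indices $l$ with $X(a,c_l)>\theta$. The signatures of $b$ and $c$ are defined in the same way from $g_2(b,c_l)$ and $Y(c,c_l)$. For $i=1,2$, let $\eta_i$ be the probability under $P_i$ that the two signatures differ. The threshold $\theta$ separates two numbers with probability at most four times their distance, so (\ref{close}) gives
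\begin{equation}
\Ex(\eta_1+\eta_2)\le252\,n\kappa .\label{eta}
\end{equation}

Let $T$ be the set of pairs $(a,c)$ for which some $b$ has both $g_1(a,b)<1/8$ and $g_2(b,c)<1/8$. For fixed $a$, let $C_a$ be the set of $c$ with $(a,c)\in T$ that have the same signature as $a$. We claim that
\begin{equation}
\Ex\,\mu(C_a)\le\frac1{n+1}.\label{sparse}
\end{equation}
Add one more independent sample $c_0$. Call $j\in\{0,\dots,n\}$ special if $(a,c_j)\in T$ and if, for all $l\ne j$, the conditions $X(a,c_l)>\theta$ and $Y(c_j,c_l)>\theta$ are equivalent. Suppose that two different indices $j$ and $l$ are special. Then $X(a,c_l)<1/4<\theta$, and so $Y(c_j,c_l)\le\theta<1/2$. Likewise $Y(c_l,c_j)<1/2$, which contradicts (\ref{anti}). Hence at most one index is special. By symmetry, $0$ is special with probability at most $1/(n+1)$, and this is (\ref{sparse}).

Step 4. We now use the dimension. Consider the matrices $U=(\langle a|b\rangle)$, $V=(\langle b|c\rangle)$ and $W=UV=(\langle a|c\rangle)$. Each has operator norm $1$ and Hilbert-Schmidt norm $\sqrt d$. In this step $\|\cdot\|$ is the Hilbert-Schmidt norm. The numbers $P_0(a,c)=|W_{ac}|^2/d$ form a probability distribution, and we shall bound $P_0(T)$ from below.

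Put $\delta=16\kappa$. By (\ref{G}), the event $g_i\ge1/8$ has probability at most $\delta$ under $P_i$. Define
\[
r(a)=\!\!\sum_{b:\,g_1\ge1/8}\!\!|U_{ab}|^2,\qquad r(c)=\!\!\sum_{b:\,g_2\ge1/8}\!\!|V_{bc}|^2 .
\]
Each of these sums to at most $\delta d$ over its argument. Call $c$ heavy if $r(c)>100\,\delta d\,\mu(c)$. The heavy outcomes have total probability at most $0.01$.

Obtain $\tilde U$ and $\tilde V$ from $U$ and $V$ by setting to zero all entries between different signatures, and also the heavy columns of $V$. These matrices are direct sums of submatrices, so their operator norms are at most $1$. Moreover $\|U-\tilde U\|^2=\eta_1d$ and $\|V-\tilde V\|^2\le(\eta_2+0.01)d$. Let $U_1$ be the part of $\tilde U$ where $g_1\ge1/8$, and $V_1$ the part of $\tilde V$ where $g_2\ge1/8$. Both have norm at most $\sqrt{\delta d}$. With $J=U_1V_1$ we have
\begin{gather}
(\tilde U-U_1)(\tilde V-V_1)=W-R+J,\label{prod}\\
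R=(U-\tilde U)V+\tilde U(V-\tilde V)+U_1\tilde V+\tilde UV_1,\nonumber\\
\|R\|\le\sqrt d\,\bigl(\sqrt{\eta_1}+\sqrt{\eta_2+0.01}+2\sqrt\delta\,\bigr).\label{R}
\end{gather}

The left side of (\ref{prod}) vanishes outside the set $\tilde T\subset T$ of pairs with $c\in C_a$ and $c$ not heavy. Let $W'$ be the part of $W$ outside $\tilde T$, and $J'$ the part of $J$ inside $\tilde T$. The inner product of (\ref{prod}) with $W'$ gives
\begin{align}
\|W'\|^2&=\langle W',R\rangle-\langle W,J\rangle+\langle W,J'\rangle\nonumber\\
&\le\sqrt d\,\|R\|+\delta d+\sqrt d\,\|J'\| ,\label{W}
\end{align}
where we used $|\langle W,J\rangle|\le\|W^\dagger U_1\|\,\|V_1\|\le\delta d$. By the Cauchy-Schwarz inequality, $|J_{ac}|^2\le r(a)r(c)$. Together with (\ref{sparse}), this yields
\begin{equation}
\Ex\|J'\|^2\le\sum_ar(a)\,\frac{100\,\delta d}{n+1}\le\frac{100\,\delta^2d^2}{n+1}.\label{J}
\end{equation}
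Since $1-P_0(T)\le\|W'\|^2/d$, we average (\ref{W}) and insert (\ref{eta}), (\ref{R}) and (\ref{J}). By concavity of the square root,
\begin{align}
1-P_0(T)\le{}&\sqrt{2(252\,n\kappa+0.01)}+2\sqrt\delta+\delta\nonumber\\
&+10\,\delta\sqrt{d/(n+1)} .\label{final}
\end{align}

Step 5. Choose $n=\lfloor1/(25200\kappa)\rfloor$. The first term of (\ref{final}) is at most $0.2$. By (\ref{kappa}), the next two add up to less than $0.082$, and the last is at most $25400\sqrt{\kappa^3d}<0.026$. Hence $P_0(T)>0.69$. The hypotheses (\ref{G}) are symmetric under the exchange of $B_1$ and $B_2$. So the set $T'$ of pairs $(a,c)$ for which some $e$ has $g_3<1/8$ and $g_4<1/8$ also satisfies $P_0(T')>0.69$. The sets $T$ and $T'$ must then have a pair in common. This gives outcomes $a,b,c,e$ with $\sum_ig_i<1/2$, contrary to (\ref{G}). The proof of (\ref{main}) is complete.

Let us compare these results with the Fourier measurements of Refs.~\cite{cglmp,fu}. One might suspect that another inequality would extract more from them, but this is not so for large $d$. In the notation of Ref.~\cite{cglmp}, their joint probabilities depend only on the differences $A_1-B_1$, $B_1-A_2-1$, $A_2-B_2$ and $B_2-A_1$ modulo $d$. Each difference takes the value $r$ with probability
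\begin{equation}
\frac1{2d^2\sin^2[\pi(r+1/4)/d]}\ge\frac8{\pi^2(4r+1)^2}.\label{four}
\end{equation}
Any four differences that add up to $-1$ can be produced locally, with $A_1$ uniformly random. For $1\le r\le d/2$, give the weight $\lambda_r=32/[\pi^2(4r-1)^2]$ to a random permutation of $(-r,r-1,0,0)$. The total weight $\lambda$ is less than $0.52$. For each pair of settings, this assigns $\lambda_r/4$ to the difference $-r$, the same to $r-1$ when $r\ge2$, and $\lambda_1/4+\lambda/2<8/\pi^2$ to $0$. None of these exceeds (\ref{four}).

The remaining probabilities have weight $1-\lambda$ and uniform marginals. By the model $(M_{13}+M_{24})/2$, they become local when mixed with an equal weight of noise. So the Fourier measurements violate no Bell inequality for $v\le1/(2-\lambda)$. As $d$ grows, $\lambda$ increases to $0.5150\ldots$, and for $d\ge2048$ it exceeds $0.514$, which gives locality up to $v=0.672$. In view of (\ref{mainN}), the Fourier measurements are not the most noise-resistant von Neumann measurements for any sufficiently large $d$. The noise claim of Ref.~\cite{oqp}, understood as a comparison among all two-setting tests, is therefore false.

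A counterexample already occurs at $d=2^{11}=2048$, with measurements on single qubits. Three qubit pairs are measured in the computational basis and supply the labels. The other eight are all measured with the same optimal CHSH settings, a form of repetition used in Ref.~\cite{mv}. Let $\nu$ be the number of these eight pairs that fail the CHSH condition for the chosen settings. In (\ref{Q}), take $f=0$ for different labels, and otherwise $f=(3-\nu)/2$ truncated to $[-1,1]$. For fixed local outcomes, each qubit pair fails for at least one pair of settings, so the four values of $\nu$ add up to at least $8$. If the labels agree, either some weight is $-1$, or all the weights are at most $(3-\nu)/2$. In both cases $I\le2$, and Case 2 applies if the labels do not agree.

In the state $|\Phi\rangle$, the number $\nu$ is binomial with $p=\sin^2(\pi/8)$. Since $f\ge1-\max(\nu-1,0)/2$,
\begin{equation}
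I\ge4-2[\,8p-1+(1-p)^8\,]>3.093 .
\end{equation}
In white noise the labels agree with probability $1/8$ and $p$ is replaced by $1/2$, which gives $I=-105/512$. The inequality is thus violated for $v\ge0.669$, while the Fourier measurements are local up to $0.672$.

The role of the labels is to make noise recognizable, and this works for any fixed numbers $n_A,n_B\ge2$ of settings. For POVMs and for orthonormal bases alike, the critical visibility tends to
\begin{equation}
\frac{n_A+n_B-2}{n_An_B}\qquad(d\to\infty).\label{many}
\end{equation}
For a local model at this visibility, choose $i$ and $j$ at random; compare the model for detector losses in Ref.~\cite{mp}. Draw $A_i$, and then all $B_{j'}$ with $j'\ne j$ conditioned on it. Independently draw $B_j$, and then all $A_{i'}$ with $i'\ne i$ conditioned on it. Exactly $n_A+n_B-2$ pairs follow the quantum distribution, and the others follow white noise.

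For the converse, let each block be a tensor product, with one copy of construction (ii) for each choice of two settings on each side. A party uses any basis on the factors that do not involve its setting. Give a pair of outcomes the weight $0$ for blanks or different labels. For equal labels, give it the weight $1$ if $\Delta=0$ in every factor that involves both settings, and $-n_An_B$ otherwise. Now fix all outcomes locally. If two settings on each side share a label, Case 3 makes the total weight negative. If not, the pairs with equal labels form a disconnected forest of stars, which has at most $n_A+n_B-2$ edges. As $k,m\to\infty$, the total weight tends to $n_An_B$ for $|\Phi\rangle$ and to $0$ for white noise. This proves (\ref{many}).

The exponent $1/3$ also separates Bell nonlocality from steering. Two mutually unbiased bases steer $\rho_v$ as soon as $v>1/2+1/(2\sqrt d+2)$ \cite{cht,qvb,umg}. For large $d$ this lies below the lower bound in (\ref{main}). There is then a range of visibilities in which two settings demonstrate steering, although no Bell inequality with two settings per party is violated.

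In summary, we have found the resistance to noise of maximally entangled systems in two-setting Bell tests, up to a constant factor in the distance from its limit. There are two main conclusions. (i) A CHSH-type inequality with the correlation functions (\ref{Q}) reaches the limiting visibility $1/2$, even with complete von Neumann measurements. Neither the CGLMP inequality nor the Fourier measurements are therefore optimal against noise. (ii) With general measurements, the distance from $1/2$ is exactly of order $d^{-1/3}$. For von Neumann measurements we have only placed it between the orders $d^{-1/3}$ and $d^{-1/5}$. The exact order in that case remains open, as does the smallest dimension in which the CGLMP threshold can be beaten.

\end{document}
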